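\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\alg}{\mathcal{A}}
\newcommand{\df}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Loose Legendrians and Normal Rulings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that a closed connected Legendrian submanifold of
  $\rr^{2n+1}$, $n \geq 3$, is loose unless its front has a normal
  ruling in which a sheet is allowed several partners.  Thus the
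  failure of a finite combinatorial test implies an $h$-principle for
  the Legendrian itself, in its own dimension.  For fronts with no
  singularities of codimension two, the test decides looseness.  We
  deduce that the Legendrian knots which, like the zigzag, force
  looseness whenever they occur as a cross-section in these dimensions
  are exactly the knots whose contact homology vanishes.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Legendrian submanifolds have a rigid side and a flexible side.  On the
rigid side is Legendrian contact homology, which Chekanov \cite{chv}
defined combinatorially for knots in $\rr^3$, and which Etnyre, Ng and
Sabloff \cite{ens} lifted to $\zz[t,t^{-1}]$ and identified with a
count of holomorphic disks.  On the flexible side is Murphy's theorem
\cite{murphy} that \textbf{loose} Legendrians, those of dimension at
least two that contain a suitable zigzag, are classified by homotopy
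theory.  Contact homology vanishes in the presence of a zigzag.

One would like a converse.  The invariants should mark the exact
boundary of flexibility, so that an algebraic proof of their vanishing
can be turned into an isotopy that produces a zigzag.  Much of the
evidence has been negative.  Sivek \cite{sivek:maxtb} found a knot with
vanishing contact homology that has maximal Thurston--Bennequin
invariant, and hence no zigzag.  Ekholm \cite{ekholm} found non-loose
spheres of every higher dimension whose contact homology, with its
usual coefficients, is zero.  The closest positive result we know is
due to Murphy \cite{murphy:arboreal}, who showed that sheaves detect
looseness for closed subsets of the link of a linear arboreal
singularity.  Lazarev, Sylvan and Tanaka \cite{lst} study related
questions for Weinstein sectors, allowing the dimension to be raised
arbitrarily.  For a given smooth Legendrian, the standard way to prove
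looseness is still to find the zigzag by hand, as in
\cite{casals-murphy}.

The first goal of this paper is a converse that applies to arbitrary
fronts and does not change the dimension.  It is phrased in terms of
the normal rulings of Chekanov--Pushkar \cite{cp} and Fuchs
\cite{fuchs}.  A normal ruling pairs off the sheets of a front, subject
to rules at the cusps and crossings.  In a \textbf{branched ruling}
(Definition~\ref{defn:ruling}) a sheet may have more than one partner.
The existence of a branched ruling can be tested in polynomial time.

\begin{theorem}
  \label{thm:main}
  Let $L \subset \rr^{2n+1}$ be a closed connected Legendrian
  submanifold with generic front, and let $n \geq 3$.  If the front has
  no branched ruling, then $L$ is loose.
\end{theorem}

Rulings are usually extracted from a generating family \cite{cp}, an
augmentation \cite{fi, sabloff} or a sheaf \cite{stz}.
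Theorem~\ref{thm:main} extracts one from non-looseness alone.  Call a
front \textbf{round} if its cusp edges and crossings lie over disjoint
embedded hypersurfaces of $\rr^n$ and it has no other singularities.
For such fronts the criterion is exact.

\begin{theorem}
  \label{thm:round}
  If the front in Theorem~\ref{thm:main} is round, then $L$ is loose if
  and only if the front has no branched ruling.
\end{theorem}

The second goal is to say what the vanishing of the contact homology of
a knot means geometrically.  Let $\alg(K)$ be the Chekanov--Eliashberg
algebra of a Legendrian knot $K \subset \rr^3$ over $\zz/2$.  We keep
the variable $t$ of \cite{ens} but, as in \cite{ng-rutherford}, do not
let it commute with the Reeb chords.  Let $\Sigma^k K \subset
\rr^{2k+3}$ be the Legendrian $S^1 \times S^k$ obtained by spinning the
front of $K$ \cite{ees, golovko}.

\begin{theorem}
  \label{thm:knots}
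  For a Legendrian knot $K$ and any $k \geq 2$, the following are
  equivalent:
  \begin{enumerate}
  \item The homology of $\alg(K)$ vanishes.
  \item $\Sigma^k K$ is loose.
  \item Every closed connected Legendrian in $\rr^{2n+1}$, $n \geq 3$,
    that has $K$ as a cross-section is loose.
  \end{enumerate}
\end{theorem}

Spuns of stabilized knots were known to be loose \cite{drg:endo}, and
Dimitroglou Rizell and Golovko \cite{drg:instability} showed by example
that spinning can erase knotting that contact homology does not see.
Sivek's knot shows that Theorem~\ref{thm:knots} has no analogue for
$k=0$.  We do not know whether the theorems hold for Legendrian
surfaces, that is, for $n=2$ and $k=1$.  Nor do we claim a converse to
Theorem~\ref{thm:main} for fronts that are not round.

The idea of the proof is to carry out homological algebra with
isotopies.  Over a path in $\rr^n$, the front of $L$ is a Legendrian
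tangle.  When $n \geq 3$, an isotopy of this tangle can be performed
without disturbing any path already in use.  That is enough freedom to
treat blocks of sheets as if they were chain complexes, and to chase
diagrams among them.  The chase yields a barcode in the sense of
Barannikov \cite{barannikov}, and a sheet that lies on no bar yields a
zigzag.  Our substitute for elements is modeled on the ``members'' that
Mac Lane uses in abelian categories \cite[\S VIII.4]{maclane}.

After fixing notation in Section~\ref{sec:basics}, we carry out the
chase in Part I, which is elementary.  A few tangle identities are left
to an appendix to that part.  In Part II we deduce the three theorems.

\section{Basic Notions}
\label{sec:basics}

We give $\rr^{2n+1} = J^1\rr^n$ the contact form $dz - y \cdot dx$.
The \textbf{base} is $\rr^n_x$, and the \textbf{front} of a Legendrian
is its image in $\rr^n_x \times \rr_z$.  Sheets are numbered from the
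top.

A \textbf{tangle} is a front over an interval whose singularities are
finitely many transverse crossings and semicubical cusps, at distinct
interior values of $x$.  We record it as a word in these singularities.
We write $fg$ for $f$ followed on the right by $g$, and $f \ot g$ for
$f$ placed above $g$.  The reflection of $f$ in a vertical line is
$\bar{f}$.  Legendrian isotopy fixed near the ends is denoted by
$\simeq$; it is preserved by reflection.

Let $\eta$ be a left cusp and $\eps$ a right cusp.  A \textbf{zigzag}
is the tangle $(1 \ot \eta)(\eps \ot 1)$, with any number of horizontal
strands above and below it.

Let $L$ be a closed Legendrian.  A path in the base is \textbf{regular}
if it is transverse to the projection $L \to \rr^n$ and the front over
it is a tangle.  This tangle is a \textbf{cross-section} of $L$.  A
small perturbation of a regular path is regular and has the same word.
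We use two results of Murphy \cite{murphy}, valid for connected $L$ and
$n \geq 2$.  First, if $L$ has a zigzag as a cross-section, then it is
loose (see also \cite[\S 2]{casals-murphy}).  Second, formally isotopic
loose Legendrians are Legendrian isotopic.

Finally, if the front of a knot $K$ lies in $\{x>0\}$, the front of
$\Sigma^k K$ consists of those $(x,z) \in \rr^{k+1} \times \rr$ for
which $(|x|,z)$ lies on the front of $K$.  It is round.

\bigskip
\begin{center}
{\bf
Part I \break
The Combinatorial Theory
}
\end{center}
\medskip

\noindent
In Section~\ref{sec:comb} we consider a graph of tangles in which every
isotopy is available, and we show that it contains a zigzag or carries
a branched ruling.

\section{A Combinatorial Construction of Rulings}
\label{sec:comb}

\subsection{Labeled Graphs}
\label{ssec:graphs}

A \textbf{labeled graph} has a number $m \geq 0$ of sheets at each
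vertex.  Each oriented edge carries a tangle with at most one
singularity, joining the sheets at its two ends, and the reversed edge
carries the reflected tangle.  Every path thus has a \textbf{word}.  A
vertex with no sheets is \textbf{empty}.

The base of a generic front is cut into chambers by the walls that lie
under cusp edges and crossings.  The \textbf{dual graph} has a vertex
for each chamber and an edge for each wall, and it is a connected
labeled graph.  A branched ruling of a front means a branched ruling of
its dual graph.

\begin{definition}
  \label{defn:ruling}
  A \textbf{branched ruling} of a labeled graph is a symmetric
  irreflexive relation $\sim$ on the sheets at each vertex, such that:
  \begin{enumerate}
  \item Every sheet is related to at least one other.
  \item Along an edge, the relation does not change among the sheets
    that take no part in the singularity.
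  \item Two sheets that meet at a cusp are related to no third sheet.
  \item Two sheets $i$, $i+1$ that cross are not related to each other
    on either side.  Every related pair that involves one of them, on
    either side, belongs to a pass or to a switch.
  \end{enumerate}
  A \textbf{pass} consists of a relation $i \sim q$ on one side of the
  crossing and the relation $i+1 \sim q$ on the other.  A
  \textbf{switch} consists of relations $i \sim q$ and $i+1 \sim q'$
  that hold on both sides, where $q'$ precedes $q$ in the list
  \[
    i+2, \ldots, m, 1, \ldots, i-1.
  \]
\end{definition}

If every sheet has exactly one partner, this is an ungraded normal
ruling; the condition on $q'$ and $q$ is normality.  Conditions
(2)--(4) are preserved under unions of relations.  To look for a
branched ruling of a finite graph, we may therefore start with all
pairs, delete pairs that violate (2)--(4) until there are none, and
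then check (1).  This takes polynomial time.

\begin{definition}
  A labeled graph is \textbf{saturated} if, whenever a path has word
  $w$ and $w \simeq w'$, some path with the same endpoints has word
  $w'$.
\end{definition}

\begin{theorem}
  \label{thm:comb}
  Let $\Gamma$ be a connected saturated graph with an empty vertex.
  Then either the word of some path in $\Gamma$ is a zigzag, or
  $\Gamma$ has a branched ruling.
\end{theorem}

We fix such a graph $\Gamma$ and spend the rest of the section on the
proof.

\subsection{Blocks}
\label{ssec:blocks}

A \textbf{block} is a set of consecutive sheets.  It may be empty, in
which case we remember its position.  We write $AB$ for a block $A$
directly above a block $B$, and we may use one letter for two blocks of
the same size.  Taking vertical translates of a crossing and of the
cusps gives tangles
\[
  \sigma_{A,B} : AB \to BA, \qquad \eta_A : \emptyset \to AA, \qquad
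  \eps_A : AA \to \emptyset .
\]
Tangles on disjoint blocks commute.  Moreover, for $f : A \to A'$ and
$g : B \to B'$, the second and third Legendrian Reidemeister moves give
\begin{equation}
  \label{eqn:natural}
  (f \ot g)\, \sigma_{A',B'} \simeq \sigma_{A,B}\, (g \ot f).
\end{equation}
Two further tangles will recur:
\begin{align*}
  \rho_{B,E} &= (1_B \ot \eta_E)(\sigma_{B,E} \ot 1_E) : B \to EBE, \\
  \lambda_{E,B} &= (1_E \ot \sigma_{B,E})(\eps_E \ot 1_B) : EBE \to B.
\end{align*}
In $\rho$, two copies of $E$ are born below $B$ and the upper one
crosses $B$.  In $\lambda$, the lower copy of $E$ crosses $B$ and
cancels the upper one.  The next lemma is proved in
Section~\ref{sec:identities}.

\begin{lemma}
  \label{lem:id}
  The following isotopies hold.
  \begin{enumerate}
  \item Every tangle $TY \to \emptyset$ is isotopic to $(1_T \ot f)\,
    \eps_T$ for some $f : Y \to T$.
  \item Every tangle $PE \to TE'$ is isotopic to $(1_P \ot
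    f)(\sigma_{P,T} \ot 1_C)(1_T \ot g)$ for some $f : E \to TC$ and $g
    : PC \to E'$.
  \item $1_{BE} \simeq (\rho_{B,E} \ot 1_E)\, \lambda_{E,BE}$.
  \item Let $A = TA'$, let $f : E \to TC$, and put $\nu = (1_A \ot
    f)(\lambda_{T,A'} \ot 1_C)$.  For any block $B'$ there is a tangle
    $g : A'B' \to CB'A'C$ with
    \[
      (1_A \ot \bar{\lambda}_{E,B'})(\sigma_{A,EB'} \ot 1_E)
      (1_{EB'} \ot \nu) \simeq (1_T \ot g)(\bar{f} \ot 1_{B'A'C}).
    \]
  \end{enumerate}
\end{lemma}

We now return to $\Gamma$.  A path has \textbf{word $w$ on the block
$W$} if its word is $w$ there and is trivial on the sheets above and
below.  We often keep the name $W$ for the resulting block at the end
of the path.  A block at a vertex is \textbf{null} if some path from
that vertex has a word $W \to \emptyset$ on it.

A path is \textbf{passive} for $W$ if its word is composed of tangles
above $W$, tangles below $W$, and crossings of the whole of $W$ by
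other sheets.  By \eqref{eqn:natural}, passive words commute with words
on $W$.  So suppose that $\beta$ and $\beta'$ are joined by a path that
is passive for $W$, and that a path from $\beta'$ has word $w$ on $W$.
By saturation, some path from $\beta$ has word $w$ on $W$, and the
endpoints of these two paths are joined by a passive path.  We say that
the path from $\beta'$ has been \textbf{transported} to $\beta$.

\subsection{Dying and Rising}
\label{ssec:dying}

\begin{definition}
  Given blocks $TE$ at a vertex, $T$ \textbf{dies in} $E$ if some path
  from the vertex has word $(1_T \ot f)(\eps_T \ot 1_{E'})$ on $TE$,
  where $f : E \to TE'$.  Given blocks $QT$, we say that $T$
  \textbf{rises through} $Q$ if some path from the vertex has word
  $\sigma_{Q,T}$ on $QT$.
\end{definition}

It may help to picture the sheets as generators of a complex whose
differential points upward.  Then the first condition says that $T$
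becomes a boundary in $TE$, and the second that $T$ lifts to a cycle in
$QT$.

By Lemma~\ref{lem:id}(1), we get the same notion of dying if we allow
any $f : E \to YE'$ and replace $\eps_T$ by any tangle $TY \to
\emptyset$.

\begin{lemma}
  \label{lem:invariance}
  Each of the two conditions is unchanged along a path that has a word
  $g \ot h$ on the two blocks, and along a path that is passive for
  their union.
\end{lemma}

\begin{proof}
  For dying, absorb $g$ into the tangle $TY \to \emptyset$ and $h$ into
  $f$.  For rising, use \eqref{eqn:natural}.  For passive paths, use
  transport.  All of these paths may be reversed.
\end{proof}

We use Lemma~\ref{lem:invariance} from now on without comment.

\begin{lemma}
  \label{lem:rules}
  The following hold for consecutive blocks at a vertex.
  \begin{enumerate}
  \item If $T$ dies in $E$, then it dies in $EF$.  If $TT'$ dies in
    $E$, then $T$ dies in $T'E$.  If $T$ rises through $Q'Q$, then it
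    rises through $Q$.
  \item If $T$ dies in $PE$, then some path has word $(1_{TP} \ot
    f)(\lambda_{T,P} \ot 1_C)$ on $TPE$, where $f : E \to TC$.
  \item Given $QTE$, suppose that a path has word $\sigma_{Q,T}$ and
    that $T$ dies in $QE$ at its end.  Then $T$ dies in $E$ at its
    start.
  \item Given $QTE$, if $T$ dies in $E$, then it rises through $Q$.
    The converse holds if $QTE$ is null.
  \item Given $TPX$, suppose that $X$ rises through $P$ and $T$ dies in
    $PX$.  Then $T$ dies in $P$ if and only if $X$ rises through $TP$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (1) is immediate.  For (2), apply Lemma~\ref{lem:id}(2) to the
  tangle $PE \to TE'$ in the definition of dying.  The factor $g$
  commutes with the final cusp, and we stop the path before it.

  For (3) and (4), note that for $f : E \to TC$, equation
  \eqref{eqn:natural} gives
  \begin{equation}
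    \label{eqn:push}
    (\sigma_{Q,T} \ot 1_E)(1_{TQ} \ot f)(\lambda_{T,Q} \ot 1_C)
    \simeq (1_{QT} \ot f)(1_Q \ot \eps_T \ot 1_C),
  \end{equation}
  since on the left both copies of $T$ cross $Q$ and then cancel.  In
  (3), part (2) provides a path whose word is the left side, and the
  right side shows that $T$ dies in $E$.  Reading \eqref{eqn:push} from
  right to left proves the first half of (4).  If $QTE$ is null and $T$
  rises through $Q$, then $TQE$ is null at the end of the crossing, so
  $T$ dies in $QE$ there.  Now (3) gives the second half of (4).

  For (5), suppose first that $T$ dies in $P$.  After a word on $P$, we
  may assume that $P = TP'$ and that a path from our vertex has word
  $\eps_T$.  This path is passive for $P'X$, and $X$ rises through $P'$
  by (1).  So $X$ rises through $P'$ at its end.  The same path has a
  word $TP \to P'$ on the block $TP$, so $X$ rises through $TP$ at its
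  start.

  Conversely, suppose that $X$ rises through $TP$, along a path that
  runs through the configurations $TPX$, $TXP$ and $XTP$.  At the
  second of these, $T$ dies in $XP$.  By (3), applied to the reverse of
  the last step, $T$ dies in $P$ at the third.  The whole path is
  passive for $TP$, so $T$ dies in $P$ at the first.
\end{proof}

\subsection{The Relation $\sim$}
\label{ssec:relation}

A \textbf{frame} is a vertex together with a null block that has been
divided into blocks $W_1 \cdots W_m$.  Since $\Gamma$ is connected and
has an empty vertex, each vertex has a \textbf{standard frame}, whose
blocks are all of its individual sheets.

\begin{definition}
  A \textbf{member} of $W_p$ is a vertex reached from the frame by a
  path with word $f_1 \ot \cdots \ot f_m$ on $W_1 \cdots W_m$, together
  with a splitting $W_p = TT'$ at that vertex.  For a member, consider
  the conditions
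  \[
    C_q : \quad
    \begin{cases}
      T \text{ dies in } T' W_{p+1} \cdots W_q & \text{if } q \geq p, \\
      T \text{ rises through } W_{q+1} \cdots W_{p-1} & \text{if } q<p.
    \end{cases}
  \]
  The \textbf{order} of the member is the first $q$ in the list $p,
  \ldots, m, 1, \ldots, p-1$ for which $C_q$ holds.  We write $p \sim
  q$ if $q \neq p$ and some member of $W_p$ has order $q$.
\end{definition}

By Lemma~\ref{lem:rules}(4), $C_m$ holds exactly when $T$ rises through
$W_1 \cdots W_{p-1}$.  Together with Lemma~\ref{lem:rules}(1), this
shows that each condition in the list implies the next and that the
last one always holds.  We may perform $f_p$ before the other $f_j$,
and the others do not affect the conditions.  So every order is
attained by a member for which only $W_p$ has been changed.

\begin{lemma}
  \label{lem:symmetric}
  The relation $\sim$ is symmetric.
\end{lemma}

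\begin{proof}
  Let $p<q$ and $P = W_{p+1} \cdots W_{q-1}$.  A member $TT'$ of $W_p$
  has order $q$ if and only if $T$ dies in $T'PW_q$ but not in $T'P$.
  A member $XX'$ of $W_q$ has order $p$ if and only if $X$ rises
  through $P$ but not through $W_pP$.

  Call two such members at the same vertex \emph{linked} if a path from
  it has word $\lambda_{T,T'P}$ on $TT'PX$.  In that case $X$ rises
  through $T'P$ and $T$ dies in $T'PX$.  By Lemma~\ref{lem:rules}(5),
  the first member has order $q$ if and only if the second has order
  $p$.  So it suffices to link a given member to some other one.

  If $TT'$ has order $q$, then Lemma~\ref{lem:rules}(2) links it to a
  member of $W_q$ after a word on $W_q$.  If $XX'$ has order $p$, let
  $X$ rise through $P$ and apply Lemma~\ref{lem:id}(3) to the blocks
  $W_pX$.  The word $\rho_{W_p,X}$ on $W_p$ commutes with the crossing
  of $P$ by $X$.  Performing it first yields a member of $W_p$ linked
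  to $XX'$.
\end{proof}

\begin{lemma}
  \label{lem:zigzag}
  If some sheet of a standard frame is related to no other, then the
  word of some path is a zigzag.
\end{lemma}

\begin{proof}
  Let $T = W_p$ be the sheet and take $T'$ empty.  This member has
  order $p$, so $T$ dies in the empty block.  That is, a path has word
  $(1 \ot f)(\eps \ot 1_{E'})$ for some $f : \emptyset \to TE'$.  By
  the reflection of Lemma~\ref{lem:id}(1), $f \simeq \eta\,(1 \ot g)$
  for some $g$.  The factor $g$ commutes with $\eps$, so some path
  begins with $(1 \ot \eta)(\eps \ot 1)$.
\end{proof}

It remains to verify conditions (2)--(4) of
Definition~\ref{defn:ruling} for the standard frames.

\subsection{Cusps and Crossings}
\label{ssec:walls}

An edge with no singularity does not change $\sim$.  Let $\beta$ and
$\beta'$ be joined by an edge with a singularity on the sheets $i$,
$i+1$.  If it is a cusp, regard $W_i$ and $W_{i+1}$ as empty blocks on
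the side where these sheets are missing.

Let $p \neq i, i+1$.  Members in which only $W_p$ has been changed can
be transported along the edge in either direction.  Transport preserves
$C_q$ for all $q \neq i$, because the singularity lies either inside
the block in which $T$ is to die or through which it is to rise, or
outside it altogether.  This proves condition (2).  It also shows:
\begin{equation}
  \label{eqn:block}
  \text{$p$ is related to $i$ or $i+1$ at $\beta$ if and only if the
  same holds at $\beta'$.}
\end{equation}
On the side of a cusp where $W_i$ and $W_{i+1}$ are empty, $C_i$ and
$C_{i+1}$ are equivalent to the condition that precedes them, so no
member of $W_p$ has order $i$ or $i+1$.  Condition (3) now follows from
\eqref{eqn:block} and Lemma~\ref{lem:symmetric}.

From now on the edge is a crossing.  We prove condition (4) in four
steps.

\smallskip
\textbf{Step 1.}  We reduce to frames in which $i=1$.  Suppose that
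$i>1$, and let $F = W_2 \cdots W_m$.  Since $W_1F$ is null and $W_1$ is
a single sheet, Lemma~\ref{lem:id}(1) gives a path from $\beta$ whose
word turns $F$ into a single sheet.  By the first Reidemeister move, we
may continue with the word $(1 \ot \eta)(\sigma_{1,1} \ot 1)(1 \ot
\eps)$ on this sheet.  The first two factors are passive for the sheet,
so we may perform them before the word on $F$.  We arrive, along a path
that is passive for $F$, at a vertex $\beta_1$ where $F$ and the sheet
below it form a null block.  Call that sheet $W_1$ again, and give
$\beta_1$ the frame $W_2 \cdots W_mW_1$.  Transport the crossing to an
edge from $\beta_1$ to a vertex $\beta_1'$, which gets a frame in the
same way.

For $p \geq 2$, transport preserves the orders of members of $W_p$.
Indeed, the conditions $C_q$ with $q \neq 1$ concern only $F$.  In the
old frame $C_1$ says that $T$ rises through $W_2 \cdots W_{p-1}$, and
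by Lemma~\ref{lem:rules}(4) it says the same in the new frame.  The
list in Definition~\ref{defn:ruling} is also unchanged.  After $i-1$
such moves we may renumber so that $i=1$.

\smallskip
\textbf{Step 2.}  Write the two frames as $ABW_3 \cdots W_m$ at $\beta$
and $BAW_3 \cdots W_m$ at $\beta'$.  Put $E_q = W_3 \cdots W_q$, so
that $E_2$ is empty.

A \textbf{two-sided member} of $A$ consists of vertices $\gamma$ and
$\gamma'$ that are reached from $\beta$ and $\beta'$ by words on $A$
and on $B$ and are joined by a path with word $\sigma_{A,B}$, together
with a splitting $A = TA'$.  By \eqref{eqn:natural}, a word on $A$ or
on $B$ that is applied at one of the two vertices can be applied at the
other so as to give a new such pair.  In particular, every order of a
member of $A$, on either side, is attained by a two-sided member.

For a two-sided member $a$ of $A$, define its \textbf{upper} and
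\textbf{lower orders} by
\begin{align*}
  u(a) &= \min \{ q \geq 2 : T \text{ dies in } A'BE_q \text{ at }
  \gamma \}, \\
  l(a) &= \min \{ q \geq 2 : T \text{ dies in } A'E_q \text{ at }
  \gamma' \}.
\end{align*}
Make the same definitions for $B$, exchanging the two sides.

In $\sigma_{A,B}$, the block $B$ crosses first $A'$ and then $T$.  So
Lemma~\ref{lem:rules}(3) gives $l(a) \leq u(a) \leq m$.  If $l(a)=2$,
then $T$ dies in $A'$ at $\gamma'$, and hence at $\gamma$, because the
crossing is passive for $A$.  Thus $l(a)=2$ if and only if $u(a)=2$,
and in that case $a$ contributes no relation on either side.  Otherwise
$a$ contributes $1 \sim u(a)$ at $\beta$ and $2 \sim l(a)$ at $\beta'$.
It follows that the two crossing sheets are never related.

\smallskip
\textbf{Step 3.}  The next lemma is the heart of the proof.

\begin{lemma}
  \label{lem:exchange}
  If $a$ is a two-sided member of $A$ with $l(a) < u(a)$, then there is
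  a two-sided member $b$ of $B$ with $l(b) \leq l(a)$ and $u(b) \geq
  u(a)$.  The same holds with $A$ and $B$ exchanged.
\end{lemma}

\begin{proof}
  Let $E = E_{l(a)}$.  Apply Lemma~\ref{lem:id}(3) to the blocks $BE$
  at $\gamma$, and move the pair $\gamma$, $\gamma'$ along the word
  $\rho_{B,E}$ on $B$.  This does not change $u(a)$ or $l(a)$.  Now $B
  = SB'$, where $S$ has the size of $E$, and a path with word
  $\lambda_{E,B'}$ on $SB'E$ leads from $\gamma$ to a vertex $\delta$.
  The splitting $SB'$ is a two-sided member $b$, and this path shows
  that $l(b) \leq l(a)$.

  At $\gamma'$, the block $T$ dies in $A'E$.  By
  Lemma~\ref{lem:rules}(2), a path with a word $\nu$ on $AE$, as in
  Lemma~\ref{lem:id}(4), leads from $\gamma'$ to a vertex $\delta'$.
  We now have a path
  \[
    \underset{\delta}{TA'B'} \longrightarrow
    \underset{\gamma}{TA'SB'E} \longrightarrow
    \underset{\gamma'}{SB'TA'E} \longrightarrow
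    \underset{\delta'}{SB'A'C}
  \]
  whose word is the left side of Lemma~\ref{lem:id}(4).  By saturation,
  there is a second path
  \[
    \underset{\delta}{TA'B'}
    \xrightarrow{\ 1_T \ot g\ }
    \underset{\delta''}{TCB'A'C}
    \xrightarrow{\ \bar{f} \ot 1\ }
    \underset{\delta'}{SB'A'C} .
  \]

  Let $q = u(a)-1$.  Since $q \geq l(a)$, we may write $E_q = EF$.
  Suppose that $u(b) \leq q$, so that $S$ dies in $B'AEF$ at $\gamma'$.
  Then $S$ dies in $B'A'CF$ at $\delta'$, and so $TC$ dies in $B'A'CF$
  at $\delta''$.  By Lemma~\ref{lem:rules}(1), $T$ dies in $CB'A'CF$
  there.  Hence $T$ dies in $A'B'F$ at $\delta$, and in $A'BEF$ at
  $\gamma$.  This says that $u(a) \leq q$, a contradiction.
\end{proof}

\textbf{Step 4.}  By symmetry between the two sides, it suffices to
consider relations that involve $A$.  Suppose that such a relation
belongs to no pass.

First let the relation be $1 \sim q$ at $\beta$.  Then $2 \not\sim q$
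at $\beta'$, so $1 \sim q$ at $\beta'$ by \eqref{eqn:block}.  There is
a two-sided member $a$ with $u(a) = q$, and necessarily $l(a) < q$.
Among all two-sided members of $A$ or $B$ with upper order at least
$q$, choose one with the least lower order $q'$.  Then $2 < q' < q$.
By Lemma~\ref{lem:exchange} and minimality, both $A$ and $B$ have
two-sided members of lower order $q'$.  So $2 \sim q'$ on both sides,
and we have a switch.

Next let the relation be $2 \sim q'$ at $\beta'$.  Then $1 \not\sim q'$
at $\beta$, so $2 \sim q'$ at $\beta$ by \eqref{eqn:block}.  There is a
two-sided member $a$ with $l(a) = q'$, and necessarily $u(a) > q'$.
Among all two-sided members of $A$ or $B$ with lower order at most
$q'$, choose one with the greatest upper order $q$.  Then $q>q'$.  By
Lemma~\ref{lem:exchange} and maximality, both $A$ and $B$ have
two-sided members of upper order $q$.  So $1 \sim q$ on both sides, and
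again we have a switch.

This proves condition (4), and with it Theorem~\ref{thm:comb}. \qed

\bigskip
\begin{center}
{\bf
Appendix to Part I \break
The Tangle Identities
}
\end{center}
\medskip

\section{Proof of Lemma~\ref{lem:id}}
\label{sec:identities}

Replacing each strand by nearby vertical translates takes isotopic
tangles to isotopic tangles.  So the first Reidemeister move holds for
blocks:
\begin{equation}
  \label{eqn:fish}
  (1_T \ot \eta_T)(\sigma_{T,T} \ot 1_T)(1_T \ot \eps_T) \simeq 1_T
  \simeq (\eta_T \ot 1_T)(1_T \ot \sigma_{T,T})(\eps_T \ot 1_T).
\end{equation}
A tangle $f : E \to E'$ may be slid around a cusp, inside a standard
neighborhood of the underlying Legendrian arc.  This gives $\eta_E (1_E
\ot f) \simeq \eta_{E'} (\bar{f} \ot 1_{E'})$.  Also, $\eta_{TC}$ is
isotopic to $\eta_T \ot \eta_C$ followed by the crossing of the two
middle blocks.  Combining these facts with \eqref{eqn:natural}, we get,
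for any $w : B \to B'$,
\begin{align}
  w\, \rho_{B',E} &\simeq \rho_{B,E}\, (1_E \ot w \ot 1_E),
  \label{eqn:rho1} \\
  \rho_{B,E}\, (1_{EB} \ot f) &\simeq \rho_{B,E'}\, (\bar{f} \ot
  1_{BE'}), \label{eqn:rho2} \\
  \rho_{B,TC} &\simeq \rho_{B,T}\, (1_T \ot \rho_{BT,C}).
  \label{eqn:rho3}
\end{align}
We also have
\begin{equation}
  \label{eqn:rho4}
  \rho_{TB,T}\, (1_T \ot \lambda_{T,B}) \simeq 1_{TB}.
\end{equation}
Indeed, on the left two copies of $T$ are born below $B$, and both
cross $B$.  By \eqref{eqn:natural} they may be born above $B$ instead,
and what remains is the left side of \eqref{eqn:fish}.

\smallskip
\textbf{Part (1).}  Given $N : TY \to \emptyset$, put $f =
\bar{\lambda}_{T,Y} (N \ot 1_T)$.  By \eqref{eqn:natural}, $1_T \ot N
\simeq \sigma_{T,TY} (N \ot 1_T)$.  Therefore
\[
  (1_T \ot f)\, \eps_T \simeq (1_T \ot \bar{\lambda}_{T,Y})
  (\sigma_{T,TY} \ot 1_T)(1_{TY} \ot \eps_T)\, N
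  = (1_T \ot \bar{\lambda}_{T,Y})\, \bar{\rho}_{TY,T}\, N .
\]
This is isotopic to $N$ by the reflection of \eqref{eqn:rho4}.

\smallskip
\textbf{Part (2).}  Given $w : PE \to TE'$, equations \eqref{eqn:rho4}
and \eqref{eqn:rho1} give
\[
  w \simeq w\, \rho_{TE',T}\, (1_T \ot \lambda_{T,E'}) \simeq
  \rho_{PE,T}\, (1_T \ot g), \qquad g = (w \ot 1_T)\, \lambda_{T,E'} .
\]
Since $\rho_{PE,T} \simeq (1_P \ot \rho_{E,T})(\sigma_{P,T} \ot
1_{ET})$, we may take $f = \rho_{E,T}$ and $C = ET$.

\smallskip
\textbf{Part (3).}  In $(\rho_{B,E} \ot 1_E)\, \lambda_{E,BE}$, two
copies of $E$ cross $B$ and then cancel.  By \eqref{eqn:natural} they
may cancel below $B$ instead, and what remains is the right side of
\eqref{eqn:fish}.

\smallskip
\textbf{Part (4).}  In the given word, two copies of $E$ are born
between $A$ and $B'$.  The upper copy crosses $A$, the block $B'$
crosses the lower copy and then $A$, and finally $\nu$ is applied to
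$AE$.  By \eqref{eqn:natural}, we may apply $\nu$ before $B'$ moves.
So the word is isotopic to
\[
  \bigl( \rho_{A,E} (1_E \ot \nu) \ot 1_{B'} \bigr)
  (1_E \ot \sigma_{A'C,B'}).
\]
Write $\lambda = \lambda_{T,A'}$.  Using \eqref{eqn:rho2},
\eqref{eqn:rho3}, \eqref{eqn:rho1} and \eqref{eqn:rho4} in turn, we
find
\begin{align*}
  \rho_{A,E} (1_E \ot \nu)
  &\simeq \rho_{A,TC}\, (1_{TC} \ot \lambda \ot 1_C)(\bar{f} \ot 1) \\
  &\simeq \rho_{A,T}\, (1_T \ot \rho_{AT,C})
     (1_{TC} \ot \lambda \ot 1_C)(\bar{f} \ot 1) \\
  &\simeq \rho_{A,T}\, (1_T \ot \lambda)(1_T \ot \rho_{A',C})
     (\bar{f} \ot 1) \\
  &\simeq (1_T \ot \rho_{A',C})(\bar{f} \ot 1).
\end{align*}
The claim follows with $g = (\rho_{A',C} \ot 1_{B'})(1_C \ot
\sigma_{A'C,B'})$. \qed

\bigskip
\begin{center}
{\bf
Part II \break
Geometric Consequences
}
\end{center}
\medskip

\noindent
In Section~\ref{sec:realize} we realize the moves of Part I by
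Legendrian isotopies, which proves Theorem~\ref{thm:main}.
Section~\ref{sec:rigid} supplies the rigid halves of the other two
theorems and the link with contact homology.  The arguments there adapt
familiar constructions \cite{fuchs, stz, nrssz} to infinite rank.

\section{From Graphs to Loose Charts}
\label{sec:realize}

A Legendrian \textbf{realizes} a finite labeled graph if the graph maps
to the base so that each edge is a regular path with the given word.
The map need not be injective.

\begin{lemma}
  \label{lem:realize}
  Let $n \geq 3$, and let $L$ realize a finite graph $\Gamma$.  Suppose
  that a path in $\Gamma$ has word $w \simeq w'$.  Form $\Gamma'$ by
  attaching to $\Gamma$ a new path with the same endpoints and with
  word $w'$.  Then some Legendrian isotopic to $L$ realizes $\Gamma'$.
\end{lemma}

\begin{proof}
  Smooth the corners of the image of the path, and perturb it.  Since
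  $n \geq 3$, we obtain an embedded regular arc $c$ with word $w$ that
  is disjoint from the image of $\Gamma$.  Join its ends to the two
  original endpoints by short regular segments with trivial words,
  disjoint from the interior of $c$.

  Choose coordinates $(s,v) \in [0,1] \times D^{n-1}$ on a thin tube
  around $c$.  Over the tube, $L$ is the same thing as a smooth family
  of embedded Legendrian tangles $L_v \subset J^1[0,1]$.  Indeed, any
  such family determines the coordinates conjugate to $v$ by the
  Legendrian condition, and it defines an embedded Legendrian.

  Let $\chi_\tau$, $\tau \in [0,1]$, be a compactly supported contact
  isotopy of $J^1(0,1)$ for which $\chi_1(L_0)$ has word $w'$.  Let $b :
  D^{n-1} \to [0,1]$ be a bump function that equals $1$ near $0$.  The
  families $\chi_{\tau b(v)}(L_v)$ define a Legendrian isotopy of $L$.
  If the support of $b$ is small, nothing changes over the image of
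  $\Gamma$ or over the two segments.  At $\tau=1$, the arc $c$ is
  regular with word $w'$.
\end{proof}

This lemma is the only place where we need $n \geq 3$.

Given a labeled graph $\Gamma$, attach a new path as in
Lemma~\ref{lem:realize} for every path and every word isotopic to its
word.  Repeat this operation countably many times.  The union
$\widehat{\Gamma}$ is saturated.

\begin{proposition}
  \label{prop:graph}
  Let $L \subset \rr^{2n+1}$, $n \geq 3$, be closed, connected and not
  loose.  Let $\Gamma$ be a connected labeled graph with an empty
  vertex, all of whose finite subgraphs are realized by $L$.  Then
  $\widehat{\Gamma}$ has a branched ruling.
\end{proposition}

\begin{proof}
  Otherwise, by Theorem~\ref{thm:comb}, the word of some path in
  $\widehat{\Gamma}$ is a zigzag.  This path lies in a graph obtained
  from a finite subgraph of $\Gamma$ by finitely many attachments.  By
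  Lemma~\ref{lem:realize}, a Legendrian isotopic to $L$ has a zigzag as
  a cross-section.  So $L$ is loose.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Apply Proposition~\ref{prop:graph} to the dual graph $\Gamma$ of the
  front, in which the unbounded chamber is an empty vertex.  A branched
  ruling of $\widehat{\Gamma}$ restricts to one of $\Gamma$.
\end{proof}

\section{Rulings, Sheaves and Contact Homology}
\label{sec:rigid}

\subsection{Systems of Complexes}

In this section, a \textbf{complex} is a $\zz/2$-vector space with an
operator $d$ of square zero.  It has no grading and may have infinite
dimension.

\begin{definition}
  A \textbf{system of complexes} on a labeled graph assigns to each
  vertex with $m$ sheets a filtered complex $0 = M_0 \subset \cdots
  \subset M_m$ in which no $M_j/M_{j-1}$ is acyclic.  We require:
  \begin{enumerate}
  \item At a crossing of the sheets $i$, $i+1$, the two complexes are
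    identified so that their filtrations agree except at $M_i$.  The
    two versions of $M_i$ give complementary subcomplexes of
    $M_{i+1}/M_{i-1}$.
  \item At a cusp on the sheets $i$, $i+1$, the complex
    $M_{i+1}/M_{i-1}$ is acyclic.  The filtered complex on the other
    side is quasi-isomorphic to the one obtained by omitting $M_i$ and
    $M_{i+1}$.
  \item Along any other edge, the two filtered complexes are
    isomorphic.
  \end{enumerate}
\end{definition}

\begin{lemma}
  \label{lem:system}
  A branched ruling gives a system of complexes in which each
  $M_j/M_{j-1}$ has countably infinite dimension and zero differential.
\end{lemma}

\begin{proof}
  For a related pair $p<q$, a \emph{bar} is the complex with generators
  $e_p$ and $e_q$, in filtration levels $p$ and $q$, and with $de_q =
  e_p$.  At each vertex, take the sum of countably infinitely many bars
  for each related pair.  Only the condition at a crossing needs proof.

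  Every pair that involves $i$ or $i+1$ belongs to a pass or a switch,
  and all multiplicities are infinite.  So the bars for these pairs, on
  one side, can be divided into infinitely many single bars for each
  pass and infinitely many pairs of bars for each switch.  We define
  the new $M_i$ on each summand.  For a pass, exchange the levels $i$
  and $i+1$.  For a switch with $i \sim q$ and $i+1 \sim q'$, give $e_i
  + e_{i+1}$ level $i$ and $e_{i+1}$ level $i+1$.  The result is again
  a sum of two bars for the same two pairs:
  \[
  \begin{array}{lll}
    i+1 < q' < q: & e_q + e_{q'} \mapsto e_i + e_{i+1}, &
      e_{q'} \mapsto e_{i+1}; \\
    q < i < q': & e_i + e_{i+1} \mapsto e_q, &
      e_{q'} \mapsto e_{i+1}; \\
    q' < q < i: & e_i + e_{i+1} \mapsto e_q + e_{q'}, &
      e_{i+1} \mapsto e_{q'}.
  \end{array}
  \]
  The new filtered complex has infinitely many bars for each related
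  pair on the other side of the crossing, and no other bars.
\end{proof}

\begin{lemma}
  \label{lem:nonloose}
  Let $L$ be a closed connected Legendrian of dimension at least two
  with a round front.  If its dual graph has a system of complexes,
  then $L$ is not loose.
\end{lemma}

\begin{proof}
  We recall the local description of sheaves with singular support in a
  front \cite[\S 3.3]{stz}.  Such a sheaf has a complex for each region
  and a map across each sheet.  At a cusp, the composite of the two
  maps is a quasi-isomorphism.  At a crossing, the square of four maps
  has acyclic total complex.

  Regard each $M_j$ as a periodic chain complex.  Over a chamber, place
  $M_j$ on the region that lies below exactly $j$ sheets, and use the
  inclusions as maps.  Near a wall, the front is the product of the
  wall with a single cusp or crossing, and conditions (1) and (2) give
  a sheaf there.  The walls are disjoint, so these sheaves glue along
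  collars with no further condition.  We obtain a sheaf on $\rr^{n+1}$
  whose singular support is all of $L$.  By \cite{gks}, in the version
  for unbounded complexes \cite{kuo}, every Legendrian isotopic to $L$
  is then also the singular support of a sheaf.

  If $L$ were loose, it would be isotopic to its stabilization along a
  domain of Euler characteristic zero, since the latter is loose and
  formally isotopic to $L$ \cite[Chapter 7]{ce}.  The front of this
  stabilization contains the product of a disk with a cusp whose two
  branches go on to cross.  Let $\phi$ be the map from the region above
  both branches to the region below them.  By the cusp condition, the
  cone of $\phi$ is acyclic.  By the crossing condition, it has the
  cone of the map across the upper branch as a direct summand.  So that
  branch is not in the singular support, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
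  Combine Theorem~\ref{thm:main} with Lemmas~\ref{lem:system} and
  \ref{lem:nonloose}.
\end{proof}

\subsection{The Chekanov--Eliashberg Algebra}

Put $K$ in plat position with $m$ strands.  Let $a_1, \ldots, a_s$ be
its crossings, from left to right, and let $c_1, \ldots, c_{m/2}$ be
its right cusps.  We put a base point, with its own invertible variable
$t_j$, at each right cusp.  There are DGA maps in both directions
between the resulting algebra $\alg$ and the algebra with one base
point \cite[\S 2]{ng-rutherford}, so one is acyclic if and only if the
other is.

We recall the differential in matrix form \cite{ng, sivek:bordered,
nrssz}.  Let $D_r$ be the strictly upper triangular $m \times m$ matrix
over $\alg$ that counts the half-disks to the left of a vertical line
drawn after the $r$-th crossing.  The matrix $D_0$ has ones in the
positions $(2j-1,2j)$ and zeros elsewhere.  If $a_r$ involves the
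strands $i$, $i+1$, let $R_r$ be the identity matrix with the block
$\left( \begin{smallmatrix} a_r & 1 \\ 1 & 0 \end{smallmatrix} \right)$
in those rows and columns.  Then $\df D_r = D_r^2$ and
\begin{equation}
  \label{eqn:dga}
  \begin{split}
    \df a_r &= (D_{r-1})_{i,i+1}, \qquad
    D_r = R_r^{-1} (D_{r-1} R_r + \df R_r), \\
    \df c_j &= t_j^{\pm 1} + (D_s)_{2j-1,2j}.
  \end{split}
\end{equation}
We regard the plat as a labeled graph, namely a path with empty ends.

\begin{lemma}
  \label{lem:dga}
  If the plat has a branched ruling, then $H(\alg) \neq 0$.  If
  $H(\alg) \neq 0$, then the plat has a system of complexes.
\end{lemma}

\begin{proof}
  Given a branched ruling, take the system of Lemma~\ref{lem:system},
  and let $V$ be a vector space of countably infinite dimension.  We
  define $\varphi(a_r) \in \mathrm{End}(V)$ inductively so that the
  filtered complex after the $r$-th crossing is identified with $(V^m,
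  \varphi(D_r))$, filtered by its first $j$ factors.  For $r=0$ there
  is such an identification, since only the two sheets of each left
  cusp are related.

  At the crossing $a_r$, the complex $M_{i+1}/M_{i-1} = V \oplus V$ is
  a sum of two subcomplexes with zero differential.  Hence $\varphi(\df
  a_r) = 0$.  The new $M_i$ gives a complement to $V \oplus 0$, which
  has the form $\{(av,v)\}$ for a unique $a \in \mathrm{End}(V)$.  Put
  $\varphi(a_r) = a$.  By \eqref{eqn:dga}, changing coordinates by
  $\varphi(R_r)$ completes the inductive step.

  At the right cusps, the entries $\varphi(D_s)_{2j-1,2j}$ are
  invertible, and we define $\varphi(t_j)$ so that $\varphi(\df c_j) =
  0$.  Thus $\varphi : \alg \to \mathrm{End}(V)$ is a unital algebra
  map with $\varphi \circ \df = 0$, and $1$ is not a boundary.

  Now suppose that $H(\alg) \neq 0$.  After the $r$-th crossing, take
  the space of column vectors $\alg^m$ with differential $\df + D_r$,
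  filtered by its first $j$ factors.  Each $M_j/M_{j-1}$ is $\alg$.  By
  \eqref{eqn:dga}, $R_r$ is an isomorphism from the $r$-th complex to
  the previous one, and it satisfies the crossing condition.  At the
  cusps, the relevant entry of $D_0$ or $D_s$ is homologous to a unit,
  so $M_{2j}/M_{2j-2}$ is acyclic.  At the vertices between successive
  cusps, omit the corresponding steps of the filtration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
  Suppose that a non-loose Legendrian as in (3) has $K$ as a
  cross-section.  Let $\Gamma$ be the corresponding labeled path.  Then
  $\widehat{\Gamma}$ contains a path whose word is a plat for $K$.  By
  Proposition~\ref{prop:graph} this plat has a branched ruling, so
  $H(\alg) \neq 0$ by Lemma~\ref{lem:dga}.  Hence (1) implies (3).

  Next, (3) implies (2), because $K$ is the cross-section of $\Sigma^k
  K$ over a radial segment.

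  Finally, an isotopy of $K$ spins to an isotopy of $\Sigma^k K$, so we
  may assume that the dual graph of $\Sigma^k K$ is a plat.  If
  $H(\alg) \neq 0$, then $\Sigma^k K$ is not loose by
  Lemmas~\ref{lem:dga} and \ref{lem:nonloose}.  Hence (2) implies (1).
\end{proof}

Legendrian knots with the same smooth type and the same $tb$ and $r$
are formally isotopic \cite[Appendix]{murphy}, and therefore so are
their spuns.  Murphy's theorem now gives the following.

\begin{corollary}
  Let $K$ and $K'$ be oriented Legendrian knots with the same smooth
  type and the same $tb$ and $r$.  If $\alg(K)$ and $\alg(K')$ are
  acyclic, then $\Sigma^k K$ and $\Sigma^k K'$ are Legendrian isotopic
  for every $k \geq 2$.
\end{corollary}

\section{Examples}
\label{sec:ex}

\subsection{The knot $m(10_{132})$.}
Sivek \cite{sivek:maxtb} studies two representatives $K_1$ and $K_2$ of
this knot type, both with $r=0$ and with the maximal value $tb=-1$.  He
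writes down an element $x$ with $\df x = 1$ in the algebra of $K_1$.
The variable $t$ does not enter his computation, so $\alg(K_1)$ is
acyclic.  Thus $\Sigma^2 K_1 \subset \rr^7$ is loose, although no knot
isotopic to $K_1$ contains a zigzag.  He also shows that Chekanov's
algebra of $K_2$, which is a quotient of $\alg(K_2)$, is not acyclic.
So $\Sigma^2 K_2$ is formally isotopic to $\Sigma^2 K_1$ but is not
loose.

\subsection{The torus knot $T(3,-4)$.}
The representative of maximal $tb$ has no normal ruling, but its
algebra has a two-dimensional representation \cite{sivek:maxtb}.  By
Theorem~\ref{thm:knots}, its spuns $\Sigma^k$ with $k \geq 2$ are not
loose.  So Theorem~\ref{thm:main} would be false if branched rulings
were replaced by ordinary ones.

\end{document}
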